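# Binary-Encoded Clique Is Hard on Average for Sum-of-Squares

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Sum-of-Squares needs $n^{\Omega(D)}$ monomials to refute the binary-encoded $k$-clique formula on an Erdős–Rényi graph with edge probability $n^{-2/D}$, whenever $kD\le n^{1/32}$. Nothing is assumed about the coefficients or the degree of the refutation, and the exponent is optimal up to a constant factor. In particular, ruling out an $n^{1/33}$-clique in $\mathcal G(n,1/2)$ takes $n^{\Omega(\log n)}$ monomials. The bound also holds for dense graphs whose clique number is polynomial in $n$. The proof pseudo-calibrates against a planted blow-up of the clique. An entropy argument shows that the resulting measure nearly respects low-degree inequalities that do not depend on the graph, and one such inequality shows that large coefficients are of no use.

## 1 Introduction

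Exhaustive search decides whether an $n$-vertex graph has a $k$-clique in time $n^{O(k)}$, and no algorithm with exponent $o(k)$ is known. The problem seems to be just as hard on random inputs. The largest clique of $\mathcal G(n,1/2)$ has about $2\log n$ vertices, yet the shortest known certificates that there is no clique of size $n^{0.01}$ have length $n^{\Omega(\log n)}$. Proof complexity offers a way to establish such hardness unconditionally, for one method of reasoning at a time.

The clique formula has two standard encodings. The *unary* one has a variable for every vertex, and the *binary* one names each clique member by $\log n$ bits. For the unary encoding, average-case bounds of the form $n^{\Omega(k)}$ are known for regular resolution [ABR+21]. For the binary encoding they are known for general resolution [LPRT17], with extensions to DNF resolution [DGGM24]. On very dense random graphs the binary formula is also hard for cutting planes and for bounded-depth resolution over parities [REG+26].

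Sum-of-Squares (SoS) is of special interest, since it captures the standard spectral and semidefinite methods. Its *degree* is well understood on $\mathcal G(n,1/2)$ [MPW15, BHK+19, Pan21], and degree bounds are known for complements of sparse random graphs [JPR+21, KPX24]. Much less is known about *size*. On $\mathcal G(n,1/2)$ the degree bounds are logarithmic, which is too small for the size-degree relation [AH19] to give a superpolynomial bound.

The first average-case size bound for clique in a semi-algebraic system is due to de Rezende, Potechin and Risse [RPR24]. They proved an $n^{\Omega(D)}$ bound, in either encoding, for the weaker Sherali-Adams system. Their theorem assumes polynomially bounded coefficients and $D\le 2\log n$, and they ask for both assumptions to be removed. The first is a real restriction, because large coefficients make both Sherali-Adams and SoS stronger [RW17, Hak21, GHJ+22].

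### 1.1 Our Result

For the binary encoding we remove both assumptions and replace Sherali-Adams by SoS.

**Theorem 1.1.** *Let $D$ be at least a large enough constant and let $kD\le n^{1/32}$. If $G\sim\mathcal G(n,n^{-2/D})$, then asymptotically almost surely every Sum-of-Squares refutation of the binary $k$-clique formula over $G$ contains $n^{\Omega(D)}$ distinct monomials.*

The refutation may use twin variables, arbitrary real coefficients and arbitrary degree. Refutations with $n^{O(D)}$ monomials exist as soon as $k\ge D+2$, so the bound is tight. It gives $n^{\Omega(\log n)}$ on $\mathcal G(n,1/2)$ for all $k\le n^{1/33}$. Taking $D=k-2$, it gives $n^{\Omega(k)}$ for all large $k\le n^{1/64}$. To our knowledge, no superpolynomial bound on monomial size with twin variables was known for a clique formula over $\mathcal G(n,1/2)$, even for Sherali-Adams.

For the unary encoding we obtain less. We get the optimal degree bound $\Omega(D)$, and the size bound $n^{\Omega(D)}$ for SoS refutations of degree at most $n^{1-\delta}$ (Corollary 3.3). The question of [RPR24] remains open for unary refutations of higher degree.

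The proof builds on several known ideas. Pseudo-calibration is from [BHK+19], and the use of a measure that satisfies the axioms only approximately follows [RPR24]. The passage from degree to size is a random restriction as in [LPRT17]. Replacing a matrix-valued certificate by a low-degree square on a random subset of the input goes back to [LRS15], and was brought to planted problems in [HKP+17]. Our version of this step, Theorem 6.3, is close in spirit to the recent exponential lower bounds on positive semidefinite rank [OAI26, KL26, BI26], and we prove it in full. Controlling coefficients through a spectral gap modulo the axioms is the approach of [RW17]. There the gap comes from actual solutions. Our formula has none, and we get the gap from a pseudo-planted blow-up of the clique.

### 1.2 Organization

Section 2 fixes notation. Section 3 states the main theorem, reduces it to a degree bound and defines our pseudo-measure. Section 4 introduces a pseudorandomness property called tameness. Section 5 proves the degree bound for tame graphs, and Section 6 shows that random graphs are tame. Section 7 lists open problems.

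## 2 Preliminaries

We write $\log$ for the binary logarithm. Throughout, $n=2^b$.

### 2.1 Functions and Matrices

Every real function on a Boolean cube is a linear combination of *characters*, the $\pm1$-valued parities. Its degree is the largest number of bits in a character that occurs. We write $\|f\|=(\mathbb E f^2)^{1/2}$ for the norm under the uniform distribution. Bonami's inequality [O'D14, Chapter 9] states that
$$\|f^2\|\le 3^{\deg f}\|f\|^2. \tag{2.1}$$

Let $F$ be a function, possibly matrix-valued, of independent random variables $z_1,\dots,z_L$. Its *Efron–Stein components* are
$$F_S=\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}\,\mathbb E[F\mid z_{S'}].$$
They are orthogonal, they sum to $F$, and $F_S$ depends only on $z_S$.

For matrices, $\|\cdot\|_{\rm F}$ is the Frobenius norm and $\|\cdot\|_{\rm op}$ the operator norm. For positive semidefinite $A,B$ let
$$\mathrm{KL}(A\|B)=\operatorname{tr}(A\ln A-A\ln B-A+B).$$
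We use that this relative entropy is jointly convex in $(A,B)$ [Lin74].

### 2.2 Clique Formulas

We work in the block model $\mathcal G(n,k,p)$. There are $k$ *blocks* $V_1,\dots,V_k$, each a copy of $\{0,1\}^b$. Vertices in different blocks are adjacent independently with probability $p$. We write $G(u,v)\in\{0,1\}$ for the edge indicator. A *tuple* is an element $t\in V_1\times\dots\times V_k$.

The *binary clique formula* has a variable $y$ and a twin $\bar y=1-y$ for each of the $kb$ bits of a tuple. For $v\in V_i$ let $x_v$ be the monomial of degree $b$ that indicates $t_i=v$. The axioms are $x_ux_v=0$ for all non-adjacent $u,v$ in different blocks.

For a graph without blocks, all $k$ strings range over the whole vertex set, and the axioms forbid two of them to be equal or non-adjacent.

The *unary clique formula* treats the $x_v$ as Boolean variables with twins. It has the same edge axioms, together with the block axioms $\sum_{v\in V_i}x_v=1$.

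### 2.3 Semantic Sum-of-Squares

An *SoS refutation* of the binary formula is an identity
$$\sum_{u,v}g_{uv}\,x_ux_v+\sum_j q_j^2=-1 \tag{2.2}$$
between functions of the tuple. The first sum is over the axioms, and the $g_{uv}$ and $q_j$ are real polynomials in the variables and their twins. The *size* is the number of distinct monomials in these polynomials, and the *degree* is their largest degree. Unary refutations are defined likewise, with multiples of the block axioms allowed.

We do not charge for Boolean axioms, so our bounds also hold for the usual syntactic system. Every monomial equals its own square, so they hold for Sherali-Adams too.

Suppose $p=n^{-2/D}$ and $k\ge j=\lceil D\rceil+2$. The expected number of cliques on the first $j$ blocks is $n^jp^{\binom j2}\le 1/n$. If there is none, then $1=\sum x_{v_1}\cdots x_{v_j}$ is a sum of $n^j$ multiples of axioms. This is the upper bound mentioned in the introduction.

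## 3 Main Theorem and Proof Overview

**Theorem 3.1 (Main theorem).** *There are constants $c_0,D_0>0$ such that the following holds for $D\ge D_0$ and $kD\le n^{1/30}$. Asymptotically almost surely, the binary clique formula over $G\sim\mathcal G(n,k,n^{-2/D})$ has no SoS refutation of size at most $n^{c_0D}$.*

We derive it from a degree bound, which is also tight.

**Theorem 3.2.** *There are constants $c_1,D_1>0$ such that the following holds for $D\ge D_1$ and $kD\le n^{1/24}$. Asymptotically almost surely, the binary clique formula over $G\sim\mathcal G(n,k,n^{-2/D})$ has no SoS refutation of degree at most $c_1D\log n$.*

A monomial of this degree may involve many more blocks than there are vertices in any clique of $G$. This is what distinguishes Theorem 3.2 from degree bounds for the unary formula.

### 3.1 From Degree to Size

*Proof of Theorem 3.1.* Divide the bit positions of each block into groups of ten. Set one random position of each group, and all leftover positions, to random values. This leaves $b'=9\lfloor b/10\rfloor\ge 0.8b$ bits per block.

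The restricted formula is the clique formula of a graph $G'\sim\mathcal G(n',k,n'^{-2/D'})$, where $n'=2^{b'}$ and $D'=Db'/b$. We have $kD'\le n'^{1/24}$.

Put $w=c_1D'b'$. A monomial that mentions more than $w$ positions remains non-zero with probability at most $e^{-w/20}$. So if $G$ has a refutation of size at most $\frac12e^{w/20}=n^{\Omega(D)}$, then with probability at least $1/2$ over the restriction, $G'$ has one of degree at most $w$. By Theorem 3.2 the latter event has probability $o(1)$. ∎

Theorem 1.1 follows by setting the first $\lceil\log k\rceil$ bits of the $i$th string to $i-1$. This gives the block model with blocks of size at least $n/2k$.

**Corollary 3.3.** *Fix $0<\delta<1$. Let $D$ be at least a large constant depending on $\delta$, let $kD\le n^{\delta/30}$, and let $G\sim\mathcal G(n,k,n^{-2/D})$. Asymptotically almost surely, every SoS refutation of the unary formula has degree $\Omega(D)$, and every such refutation of degree at most $n^{1-\delta}$ has size $n^{\Omega(\delta^2D)}$.*

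*Proof.* Replacing each unary variable by its binary monomial makes the block axioms vanish and multiplies the degree by at most $b$. Thus Theorem 3.2 gives unary degree greater than $c_1D$.

For the size bound, keep $n'=2^{\lfloor0.9\delta b\rfloor}$ random vertices per block and set the other variables to $0$. The degree bound applies to the remaining graph with $D'=D\log n'/\log n\ge0.8\delta D$. A monomial of degree at most $n^{1-\delta}$ keeps $j$ or more of its vertices with probability at most $(n^{1-\delta}n'/n)^j\le n^{-\delta j/10}$. Take $j=\lceil c_1D'\rceil$ and conclude as before. ∎

The rest of the paper proves Theorem 3.2.

### 3.2 A Pseudo-Measure on Boxes

Let $p=n^{-2/D}$ and $kD\le n^{1/24}$. Fix a small constant $\eta>0$, and take $D_1$ and $n$ large in terms of $\eta$. Constants hidden in $O(\cdot)$ never depend on $\eta$. We set
$$s=\lfloor\eta D/16\rfloor,\quad T=4s,\quad d=\lfloor\eta T\rfloor\ge2,\quad \kappa=n^{1/22},\quad\gamma=n^{-1/4},\quad\varepsilon=n^{-T/2000}.$$
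Then
$$p^{-2T}\le n^{\eta}\qquad\text{and}\qquad \varepsilon\, n^{O(d)}=o(1). \tag{3.1}$$
Let $h=\lfloor\eta' b\rfloor$, where the constant $\eta'>0$ is so small that $\ell=\sum_{j\le4h}\binom bj\le n^\eta$. Let $R$ be the power of two in $[Dn^{3\eta},2Dn^{3\eta})$.

Split each block into $R$ *cells* according to the first $\log R$ bits. Let $\mathcal C$ be the set of cells. Then $|\mathcal C|=kR\le\kappa$, and each cell is a subcube of size $N=n/R\ge\kappa^{21}$.

A *box* $\xi$ picks one vertex $\xi_c$ from each cell $c$. It defines sets $B_i\subseteq V_i$ of size $R$ and their product $B=B_1\times\dots\times B_k$. For $\alpha\in[R]^k$, let $\xi_\alpha\in B$ be the tuple that uses the $\alpha_i$th cell of block $i$. If $\xi$ and $\alpha$ are uniform, then so is $\xi_\alpha$.

For $C\subseteq\mathcal C$ let $\omega_C(\xi)$ be the product of $G(\xi_c,\xi_{c'})/p$ over all pairs of cells of $C$ that lie in different blocks. For disjoint $P,J\subseteq\mathcal C$ put
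$$\widehat\omega^{P}_J=\sum_{J'\subseteq J}(-1)^{|J\setminus J'|}\omega_{P\cup J'},\qquad \widehat\omega_J=\widehat\omega^{\emptyset}_J .$$
From the definition and Möbius inversion,
$$\widehat\omega_{P\cup J}=\sum_{P'\subseteq P}(-1)^{|P\setminus P'|}\widehat\omega_J^{P'}\qquad\text{and}\qquad\sum_{P'\subseteq P}\widehat\omega_{P'\cup J}=\widehat\omega^P_J. \tag{3.2}$$

The function $\omega_{\mathcal C}=\sum_C\widehat\omega_C$ is the likelihood ratio for planting a complete $k$-partite graph on the box. We truncate it and define
$$M=\sum_{|C|\le T}\widehat\omega_C,\qquad \mu(f)=\mathbb E_\xi[M(\xi)f(\xi)],\qquad \nu(g)=\mu\big(\xi\mapsto\mathbb E_{t\in B}\,g(t)\big).$$
Thus $\mu$ acts on functions of a box, and our pseudo-measure $\nu$ acts on functions of a tuple.

### 3.3 Valid Inequalities Should Almost Hold

Consider a low-degree quadratic form that is non-negative on every box and does not depend on $G$. Suppose that $\mu$ makes it negative in some direction $x(G)$.

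We condition the matrix $x(G)x(G)^{\mathsf T}$ on the subgraph induced by a small random set of vertices. The result is very nearly the square of a function whose terms each involve the edges at few vertices. Such a square hardly distinguishes $M$ from $\omega_{\mathcal C}$, and $\omega_{\mathcal C}$ is non-negative. So the negative value must have been tiny. Section 6 carries this out.

### 3.4 Large Coefficients Should Not Help

A tiny error is fatal if the coefficients of (2.2) are huge. We therefore prove two statements that are invariant under scaling.

1. After $q$ is reduced modulo the axioms, $\nu(q^2)\ge n^{-O(d)}\|q\|^2$.
2. If $g$ is a low-degree combination of axioms, with any coefficients, then $|\nu(g)|\le\varepsilon n^{O(d)}\|g\|$.

These bounds are incompatible for $g=1+\sum_jq_j^2$.

The first statement is the reason for planting a box. A function can vanish at one tuple through cancellation between its parts. On a product set the parts can be separated by commuting projections. This gives an inequality valid on every box, which $\mu$ inherits. The second statement follows from the first.

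## 4 Tame Graphs

A function of a box is *$P$-light*, for $P\subseteq\mathcal C$, if each of its characters uses at most $4h$ bits of every cell outside $P$.

**Definition 4.1 (Test).** A *test* on a Euclidean space $\mathcal X$ is a family of quadratic forms
$$\Theta_\xi(x)=\sum_jf_j(x;\xi)\,g_j(x;\xi),$$
where $f_j$ and $g_j$ are linear in $x\in\mathcal X$ and $P_j$-light in $\xi$, with $|P_j|\le4d$. Its *weight* $\operatorname{wt}(\Theta)$ is the least $W$ such that $\sum_j(\|f_j(x)\|^2+\|g_j(x)\|^2)\le W\|x\|^2$ for all $x$. The test is *non-negative* if $\Theta_\xi(x)\ge0$ for all $\xi$ and $x$.

We need one test for each *scale* $\lambda\in\{1,2\}$. At scale $\lambda$, the letter $I$ denotes a subset of $[k]$ of size at most $\lambda d$. Let $\mathcal W_I$ be the space of functions of a tuple whose characters use at most $\lambda h$ bits of every block outside $I$. Let $\mathcal L$ be the set of characters of $\{0,1\}^b$ of degree at most $\lambda h$.

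Given a box, put $\|f\|_B^2=\mathbb E_{t\in B}f(t)^2$ and
$$\operatorname{Cor}_i(f)=\sum_{\chi\in\mathcal L}\mathbb E_{t\in B}\Big(\mathbb E_{u\in B_i}\chi(u)f(u,t_{-i})\Big)^2,\qquad \operatorname{Dev}_i=\sum_{\chi\ne\chi'\in\mathcal L}\Big(\mathbb E_{u\in B_i}\chi(u)\chi'(u)\Big)^2 .$$

Let $\mathcal X$ be the space of families $x=(q_I)_I$ with $q_I\in\mathcal W_I$, normed by $\|x\|^2=\sum_I\|q_I\|^2$. Its dimension is at most $n^{2k}$. With $q=\sum_Iq_I$, define
$$\Theta^\lambda_\xi(x)=4(kn)^{\lambda d}\|q\|_B^2+\sum_In^{|I|}\Big(\sum_{i\in I}\big(2\operatorname{Cor}_i(q_I)+4\operatorname{Dev}_i\|q_I\|_B^2\big)-\tfrac12\|q_I\|_B^2\Big).$$
This expression does not involve $G$.

**Lemma 4.2.** *$\Theta^\lambda$ is a non-negative test of weight $n^{O(d)}$.*

*Proof.* Fix a box. On functions on $B$, let $\Pi_i$ be the orthogonal projection that acts on coordinate $i$ and projects onto the span of $\mathcal L$ restricted to $B_i$. These projections commute, and $\Pi_iq_{I'}=q_{I'}$ for $i\notin I'$.

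Hence $\Pi=\prod_{i\in I}(1-\Pi_i)$ annihilates $q_{I'}$ unless $I'\supseteq I$, so $\Pi q_I=\Pi q-\sum_{I'\supsetneq I}\Pi q_{I'}$. Also $1-\Pi\preceq\sum_{i\in I}\Pi_i$. Since $\sum_{I'\supsetneq I}k^{-|I'\setminus I|}<2$, Cauchy–Schwarz gives
$$\|q_I\|_B^2\le2\|q\|_B^2+4\sum_{I'\supsetneq I}k^{|I'\setminus I|}\|q_{I'}\|_B^2+\sum_{i\in I}\|\Pi_iq_I\|_B^2 .$$
Multiply by $n^{|I|}$ and sum over $I$. On the right, $\|q\|_B^2$ gets a coefficient of at most $4(kn)^{\lambda d}$. The term $\|q_{I'}\|_B^2$ gets the coefficient $4n^{|I'|}((1+k/n)^{|I'|}-1)\le\frac12n^{|I'|}$.

Non-negativity now follows from
$$\|\Pi_if\|_B^2\le2\operatorname{Cor}_i(f)+4\operatorname{Dev}_i\|f\|_B^2 .$$
If $\operatorname{Dev}_i\le1/4$, the Gram matrix of $\mathcal L$ on $B_i$ has all eigenvalues at least $1/2$, and the first term suffices. Otherwise the second term suffices.

To see that $\Theta^\lambda$ is a test, let $\alpha'$ be $\alpha$ with its $i$th entry resampled, and let $\delta_{\chi\chi'}=\mathbb E_{u\in B_i}\chi(u)\chi'(u)$. Then
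$$\begin{aligned}\|q\|_B^2&=\textstyle\sum_{I,I'}\mathbb E_\alpha\, q_I(\xi_\alpha)\,q_{I'}(\xi_\alpha),\\ \operatorname{Cor}_i(q_I)&=\textstyle\sum_\chi\mathbb E_{\alpha,\alpha'}\,(\chi q_I)(\xi_\alpha)\,(\chi q_I)(\xi_{\alpha'}),\\ \operatorname{Dev}_i\|q_I\|_B^2&=\textstyle\sum_{\chi\ne\chi'}\mathbb E_\alpha\,\big(\delta_{\chi\chi'}\,q_I(\xi_\alpha)\big)^2,\end{aligned} \tag{4.1}$$
where $\chi$ is applied to block $i\in I$. The term $\|q_I\|_B^2$ is expanded like $\|q\|_B^2$.

In each product, both factors are light outside the at most $4d$ cells that $\alpha$ and $\alpha'$ select in the blocks of $I$ and $I'$. There are $n^{O(d)}$ averages, each with a coefficient of magnitude $n^{O(d)}$. Since $\xi_\alpha$ is uniform and $|\delta_{\chi\chi'}|\le1$, the weight is $n^{O(d)}$. ∎

**Definition 4.3 (Tame graph).** The graph $G$ is *tame* if it has the following two properties.

1. For all disjoint $P,J\subseteq\mathcal C$ of size at most $T$, every value $\sigma$ of $\xi_P$ and every character $\chi$ of $\xi_J$,
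$$\big|\mathbb E_\xi[\widehat\omega^P_J\,\chi\mid\xi_P=\sigma]\big|\le\omega_P(\sigma)\,n^{-|J|/3}.$$
2. For both scales $\lambda$ and all $x$, we have $\mu(\Theta^\lambda(x))\ge-\varepsilon\operatorname{wt}(\Theta^\lambda)\|x\|^2$.

**Theorem 4.4.** *Asymptotically almost surely $G\sim\mathcal G(n,k,p)$ is tame.*

We prove this in Section 6.

## 5 Tame Graphs Need Large Degree

**Theorem 5.1.** *If $G$ is tame, then its binary clique formula has no SoS refutation of degree at most $hd$.*

As $hd=\Omega(D\log n)$, Theorems 4.4 and 5.1 together give Theorem 3.2. In this section $G$ is tame. The scale $\lambda$ is arbitrary until Section 5.4.

For a set $I$ of blocks, let $\omega_I(t)$ equal $p^{-\binom{|I|}2}$ if $t_I$ is a clique and $0$ otherwise. Put $\|f\|_I^2=\mathbb E[\omega_If^2]$.

### 5.1 The Measure Is Locally a Measure on Cliques

**Lemma 5.2.** *If $|P|\le4d$ and $f,g$ are $P$-light, then*
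$$\big|\mu(fg)-\mathbb E[\omega_Pfg]\big|\le\gamma\sqrt{\mathbb E[\omega_Pf^2]\,\mathbb E[\omega_Pg^2]}+\varepsilon\|f\|\|g\|. \tag{5.1}$$
*Consequently, for $f,g\in\mathcal W_I$,*
$$\big|\nu(fg)-\mathbb E[\omega_Ifg]\big|\le\gamma\|f\|_I\|g\|_I+\varepsilon\|f\|\|g\|. \tag{5.2}$$

*Proof.* Fix $\xi_P=\sigma$. Let $P'\subseteq P$, and let $J$ be disjoint from $P$ with $|J|\le T$. Write the bilinear form $\mathbb E[\widehat\omega^{P'}_Jfg\mid\sigma]$ in the basis of light characters of the cells outside $P$. It is the tensor product of an identity matrix and a matrix of order at most $\ell^{|J|}$.

By Property 1 of tameness, its operator norm is at most $\omega_{P'}(\sigma)(\ell n^{-1/3})^{|J|}$. For $j\ge1$ we have
$$\sum_{|J|\ge j}(\ell n^{-1/3})^{|J|}\le2(\kappa\ell n^{-1/3})^j\le\gamma^j .$$

Now group the terms $\widehat\omega_C$ of $M$ by $J=C\setminus P$ and use (3.2).

- The group $J=\emptyset$ sums to $\omega_P$.
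- A group with $0<|J|\le T-|P|$ sums to $\widehat\omega^P_J$. Together these groups have norm at most $\gamma\,\omega_P(\sigma)$.
- Every other group is a signed sum of at most $4^{|P|}$ terms $\widehat\omega_J^{P'}$. Since $\omega_{P'}\le n^{\eta|P|}$, together they have norm at most $(4n^\eta)^{4d}\gamma^{T-4d}\le\varepsilon$.

Averaging over $\sigma$ with Cauchy–Schwarz gives (5.1). For (5.2), apply (5.1) to $f(\xi_\alpha)$ and $g(\xi_\alpha)$ and average over $\alpha$ in the same way. ∎

### 5.2 Reduced Functions Have Positive Squares

We single out two subspaces of $\mathcal W_I$. Let $\mathcal Z_I$ consist of the $f\in\mathcal W_I$ that vanish whenever $t_I$ is a clique. Let $\mathcal N_I$ consist of the $f\in\mathcal W_I$ that vanish whenever $t_I$ is *not* a clique and satisfy
$$\mathbb E_{t_i}[\omega_I(t)\chi(t_i)f(t)]=0\qquad\text{for all } i\in I,\ \chi\in\mathcal L\text{ and }t_{-i}. \tag{5.3}$$
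Note that $\|f\|\le\|f\|_I$ for $f\in\mathcal N_I$. We call a function *reduced* if it lies in $\sum_I\mathcal N_I$.

**Lemma 5.3.** *Every reduced $q$ satisfies $\nu(q^2)\ge n^{-O(d)}\|q\|^2$.*

*Proof.* Let $f\in\mathcal N_I$ and $i\in I$. We first bound the measure of the two correction terms in $\Theta^\lambda$, using the expansions (4.1).

*The term $\operatorname{Dev}_i$.* Condition on $\alpha$ and $\xi_\alpha$. Then $R\,\delta_{\chi\chi'}$ is a sum of one fixed sign and $R-1$ independent signs. Since $\chi\chi'$ has mean zero on $V_i$, the means of the independent signs add up to at most $1$ in magnitude. So the conditional second moment of $\delta_{\chi\chi'}$ is at most $(R+4)/R^2\le2/R$. By (5.1),
$$\mu(\operatorname{Dev}_i\|f\|_B^2)\le\ell^2(4/R+\varepsilon)\|f\|_I^2 .$$

*The term $\operatorname{Cor}_i$.* Fix $\chi$. By (5.2), the pairs with $\alpha'=\alpha$ contribute $\nu(f^2)/R\le2\|f\|_I^2/R$.

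For the other pairs, apply (5.1) with $P$ the set of the $|I|+1$ selected cells. Write $\xi_\alpha=(u,t_{-i})$ and $\xi_{\alpha'}=(u',t_{-i})$. No edge is required between $u$ and $u'$, so
$$\omega_P=\omega_{I\setminus i}(t)\,w(u)\,w(u'),\qquad\text{where } w(u)=\prod_{j\in I\setminus i}G(u,t_j)/p .$$
Let $m_c$ be the average of $w(u)\chi(u)f(u,t_{-i})$ over the vertices $u$ in cell $c$ of block $i$. The main terms of (5.1) add up to
$$R^{-2}\,\mathbb E_{t_{-i}}\Big[\omega_{I\setminus i}\sum_{c\ne c'}m_cm_{c'}\Big].$$
This is at most $0$, because (5.3) gives $\sum_cm_c=0$ whenever $\omega_{I\setminus i}\neq0$.

When $\omega_{I\setminus i}\ne0$, Property 1 with $|J|=1$ shows that $w$ has average at most $2$ on each cell. Hence the error terms of (5.1) add up to at most $(2\gamma+\varepsilon)\|f\|_I^2$. Summing over $\chi$,
$$\mu(\operatorname{Cor}_i(f))\le\ell\,(2/R+3\gamma)\|f\|_I^2 .$$

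*Conclusion.* Since $|I|\le D\le n^{1/24}$ and $R\ge Dn^{3\eta}$, the two bounds are still $o(\|f\|_I^2)$ after summing over $i\in I$. By (5.2), $\mu(\|f\|_B^2)=\nu(f^2)\ge(1-o(1))\|f\|_I^2$.

Write $q=\sum_Iq_I$ with $q_I\in\mathcal N_I$. Property 2 of tameness and (3.1) give
$$4(kn)^{\lambda d}\,\nu(q^2)\ge\sum_I\Big(\tfrac13n^{|I|}-\varepsilon n^{O(d)}\Big)\|q_I\|_I^2\ge\tfrac14\sum_I\|q_I\|^2\ge n^{-O(d)}\|q\|^2 .\qquad∎$$

### 5.3 Combinations of Axioms Have Small Measure

Put $\mathcal W=\sum_I\mathcal W_I$ and $\mathcal Z=\sum_I\mathcal Z_I$.

**Lemma 5.4 (Normal form).** *There is a linear map $\pi$ from $\mathcal W$ to the reduced functions that vanishes on $\mathcal Z$ and satisfies, for all $I$ and all $f\in\mathcal W_I$,*
$$f-\pi f\in\mathcal Z_I,\qquad\|\pi f\|\le n^{O(d)}\|f\|,\qquad\deg\pi f\le\deg f+b|I| .$$

*Proof.* Let $\mathcal N_{\le I}=\sum_{I'\subseteq I}\mathcal N_{I'}$. We first show by induction on $|I|$ that $\mathcal W_I=\mathcal Z_I+\mathcal N_{\le I}$. For $I=\emptyset$ we have $\mathcal N_I=\mathcal W_I$.

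Given $f\in\mathcal W_I$, choose $f'\in\sum_{i\in I}\mathcal W_{I\setminus i}$ minimizing $\|f-f'\|_I$. Let $f''$ equal $f-f'$ where $t_I$ is a clique, and $0$ elsewhere. Then $\mathbb E[\omega_If''g]=0$ for all $g\in\mathcal W_{I\setminus i}$. Taking $g=\chi(t_i)\,\mathbb E_{t_i}[\omega_I\chi f'']$ yields (5.3), so $f''\in\mathcal N_I$. Moreover $f-f'-f''\in\mathcal Z_I$. Induction handles $f'$, because $\mathcal Z_{I\setminus i}\subseteq\mathcal Z_I$.

Suppose now that $q\in\mathcal N_{\le I}$ and $f-q\in\mathcal Z_I$. Then $\|q\|_I=\|f\|_I$, so Lemma 5.3 and (5.2) give
$$n^{-O(d)}\|q\|^2\le\nu(q^2)\le2\|f\|_I^2+\varepsilon\|q\|^2 .$$
By (3.1), $\|q\|\le n^{O(d)}\|f\|_I\le n^{O(d)}\|f\|$. The case $f=0$ shows that the sum $\mathcal Z_I+\mathcal N_{\le I}$ is direct. Let $\pi_I$ be the projection onto $\mathcal N_{\le I}$ along $\mathcal Z_I$. By uniqueness, $\pi_I$ agrees with $\pi_{I'}$ on $\mathcal W_{I'}$ whenever $I'\subseteq I$.

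Each $\mathcal W_I$ is spanned by characters, and each character $\chi\in\mathcal W$ lies in $\mathcal W_I$ for a unique smallest $I$. Set $\pi\chi=\pi_I\chi$ for that $I$ and extend linearly. Then $\pi$ agrees with $\pi_I$ on every $\mathcal W_I$. In particular it vanishes on $\mathcal Z$.

Finally, let $\chi$ be a character of the blocks outside $I$. The map $f\mapsto\chi\,\mathbb E[\chi f\mid t_I]$ preserves $\mathcal Z_I$ and $\mathcal N_{\le I}$, so it commutes with $\pi_I$. Thus $\pi_I$ creates no new characters outside $I$, which gives the degree bound. ∎

**Lemma 5.5.** *Every $g\in\mathcal Z$ satisfies $|\nu(g)|\le\varepsilon n^{O(d)}\|g\|$.*

*Proof.* Group the characters of $g$ to write $g=\sum_Ig_I$ with $g_I\in\mathcal W_I$ and $\|g_I\|\le\|g\|$. Since $\pi g=0$,
$$g=\sum_I(g_I-\pi g_I).$$
The $I$th summand lies in $\mathcal Z_I$ and has norm at most $n^{O(d)}\|g\|$. For any $f\in\mathcal Z_I$ we have $\omega_If=0$, so (5.2) applied to $f$ and $1$ gives $|\nu(f)|\le\varepsilon\|f\|$. There are $n^{O(d)}$ summands. ∎

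### 5.4 Proof of Theorem 5.1

We now mark the scale by a superscript. Suppose that (2.2) is a refutation of degree at most $hd$.

A character of that degree uses more than $h$ bits in at most $d$ blocks. Hence $q_j\in\mathcal W^1$. Since $d+2\le2d$, we also have $g_{uv}x_ux_v\in\mathcal Z^2$.

Let $r_j=\pi^1q_j$ and $r_0=1$. These functions are reduced at scale $1$ and have degree at most $2bd$. From $\mathcal Z^1_I\cdot\mathcal W^1_{I'}\subseteq\mathcal Z^2_{I\cup I'}$ we get
$$q_j^2-r_j^2=(q_j-r_j)(q_j+r_j)\in\mathcal Z^2 .$$
So (2.2) implies that $g=\sum_{j\ge0}r_j^2$ lies in $\mathcal Z^2$.

Let $Q=\sum_{j\ge0}\|r_j\|^2\ge1$. By (2.1), $\|g\|\le3^{2bd}Q\le n^{4d}Q$. Lemma 5.3 at scale $1$ and Lemma 5.5 at scale $2$ now give
$$n^{-O(d)}Q\le\nu(g)\le\varepsilon\,n^{O(d)}Q,$$
which contradicts (3.1). ∎

## 6 Random Graphs Are Tame

Property 1 of tameness is Lemma 6.1. Property 2 follows by applying Theorem 6.4 to the two tests of Lemma 4.2. Together these prove Theorem 4.4.

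### 6.1 Character Sums Are Small

**Lemma 6.1.** *Property 1 holds with probability at least $1-n^{-T}$.*

*Proof.* The case $J=\emptyset$ is trivial, so fix $P,\sigma,\chi$ and $J\ne\emptyset$. Write $\widehat\omega^P_J=\omega_P\,\varphi$, where $\varphi$ is the same alternating sum with the factors for pairs inside $P$ left out. By (3.1), $|\varphi|\le(2n^\eta)^{|J|}$. For any $c\in J$, averaging $\varphi$ over the edges at $\xi_c$ gives $0$, because the terms for $J'$ and $J'\cup\{c\}$ then cancel.

Let $Z=\mathbb E_{\xi_J}[\varphi\chi]$ and $r=30T$. Expand $Z^{2r}$ as an average over $2r$ choices of $\xi_J$. A term has expectation $0$ over $G$ if some vertex is chosen exactly once. In each cell, the fraction of choices with no such vertex is at most $r^{2r}N^{-r}$. Therefore
$$\mathbb E_GZ^{2r}\le\big(2n^\eta r/\sqrt N\big)^{2r|J|}\le n^{-(2/5)\cdot2r|J|}.$$
By Markov's inequality, $|Z|>n^{-|J|/3}$ with probability at most $n^{-2r/15}=n^{-4T}$. There are at most $(kn+1)^{2T}\le n^{3T}$ choices of $P,\sigma,J,\chi$. ∎

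### 6.2 Sampled Matrices Have Low-Degree Square Roots

We first show that a small matrix cannot depend strongly on many independent variables.

**Lemma 6.2.** *Let $\Gamma$ be a random positive semidefinite matrix of order $r$ with $\operatorname{tr}\Gamma\le\tau$. Let $\rho_1,\dots,\rho_{N_0}$ be independent random variables on the same finite probability space, and put $A_v=\mathbb E[\Gamma\mid\rho_v]^{1/2}$. Then*
$$\sum_v\mathbb E\|A_v-\mathbb EA_v\|_{\rm F}^2\le\ln(r\tau)\,\mathbb E\operatorname{tr}\Gamma+1 .$$

*Proof.* The inequality $\ln x\ge1-1/x$ gives $(\sqrt a-\sqrt{a'})^2\le a\ln(a/a')-a+a'$. Apply this to each pair of eigenvalues of two matrices $A$ and $A'$, weighted by the squared inner product of their eigenvectors. Summing gives $\|A^{1/2}-A'^{1/2}\|_{\rm F}^2\le\mathrm{KL}(A\|A')$.

Let $\Gamma_v=\mathbb E[\Gamma\mid\rho_1,\dots,\rho_v]$, so that $\Gamma_0=\mathbb E\Gamma$. By independence, $\mathbb E[\Gamma_{v-1}\mid\rho_v]=\Gamma_0$. Joint convexity gives
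$$\mathbb E\|A_v-\mathbb EA_v\|_{\rm F}^2\le\mathbb E\|A_v-\Gamma_0^{1/2}\|_{\rm F}^2\le\mathbb E\,\mathrm{KL}(A_v^2\|\Gamma_0)\le\mathbb E\,\mathrm{KL}(\Gamma_v\|\Gamma_{v-1}).$$
The last quantity equals $\mathbb E\operatorname{tr}\Gamma_v\ln\Gamma_v-\mathbb E\operatorname{tr}\Gamma_{v-1}\ln\Gamma_{v-1}$, so the sum over $v$ telescopes. With $\bar\tau=\operatorname{tr}\Gamma_0$, it is at most $\bar\tau\ln\tau+\bar\tau\ln(r/\bar\tau)\le\bar\tau\ln(r\tau)+1$. ∎

Let $U_1,\dots,U_L$ be disjoint sets of $N_0$ vertices each. Let $G$ be a random graph on their union, with every pair present independently with probability $p$.

A *sample* is a sequence $\mathbf v\in U_1\times\dots\times U_L$. Its $a$th *row* $z_a\in\{0,1\}^{a-1}$ records the edges from $v_a$ to $v_1,\dots,v_{a-1}$. The rows are independent, and their distribution does not depend on $\mathbf v$.

**Theorem 6.3.** *Let $X(G)$ be positive semidefinite of order $r$ with trace at most $1$. Let $K\ge1$ and $H=\ln r+L^2+L\ln K$, and assume $KLH\le N_0$. Then for each sample there is a matrix-valued function $F=F^{\mathbf v}(z)$ with $F^{\mathsf T}F=\mathbb E[X\mid z]$, such that for a uniformly random sample*
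$$\sum_{S\subseteq[L]}K^{|S|}\,\mathbb E_{\mathbf v,z}\|F_S\|_{\rm F}^2\le5 .$$

*Proof.* For a function $F$ of some rows, let $w(F)=\sum_SK^{|S|}\mathbb E_z\|F_S\|_{\rm F}^2$. Let $Z_a$ list the edge indicators of all pairs with an endpoint in $U_{a+1}\cup\dots\cup U_L$.

We construct functions $F_a(z_1,\dots,z_a)$, depending also on $v_1,\dots,v_a$ and $Z_a$, such that
$$F_a^{\mathsf T}F_a=\mathbb E[X\mid z_1,\dots,z_a,Z_a].$$
Let $w_a$ be the average of $w(F_a)$ over $v_1,\dots,v_a$ and $Z_a$. We start with $F_0=X^{1/2}$, so $w_0\le1$.

For step $a$, write $Z_{a-1}=(Y,Z_a)$, and fix $Z_a$ and $v_1,\dots,v_{a-1}$. For each earlier row choose an orthonormal basis of functions containing the constant $1$. Let $\phi$ range over the product basis, and let $|\phi|$ be the number of its non-constant factors.

Let $\Phi(z_{<a})$ be the block column whose blocks are $K^{-|\phi|/2}\phi(z_{<a})$ times the identity of order $r$. Every function of $z_{<a}$ with $r$ columns has the form $A\Phi$ for a matrix $A$, and $w(A\Phi)=\|A\|_{\rm F}^2$.

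Write $F_{a-1}=A(Y)\Phi$ and put $\Gamma(Y)=A(Y)^{\mathsf T}A(Y)$. This matrix has order at most $r2^{L^2}$ and trace $w(F_{a-1})\le K^L$.

For $v\in U_a$ let $\rho_v$ record the edges from $v$ to $v_1,\dots,v_{a-1}$. These are independent functions of $Y$. With $A_v$ as in Lemma 6.2, viewed as a function of the value of $\rho_v$, define
$$F_a=A_{v_a}(z_a)\,\Phi(z_{<a}).$$
Then $F_a^{\mathsf T}F_a=\mathbb E_Y[F_{a-1}^{\mathsf T}F_{a-1}\mid\rho_{v_a}=z_a]$. This is the required matrix, because $Y$ is independent of $z_{<a}$ and $Z_a$. Furthermore,
$$w(F_a)=\|\mathbb EA_{v_a}\|_{\rm F}^2+K\,\mathbb E\|A_{v_a}-\mathbb EA_{v_a}\|_{\rm F}^2,$$
and the first term is at most $\mathbb E\operatorname{tr}\Gamma$.

Averaging over $v_a$ with Lemma 6.2, and then over the fixed data, we obtain
$$w_a\le w_{a-1}+\frac K{N_0}(Hw_{a-1}+1).$$
Thus $w_a+1\le(1+1/L)(w_{a-1}+1)$, and $w_L\le2e-1<5$. Take $F=F_L$. ∎

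### 6.3 Non-Negative Tests Have Almost Non-Negative Measure

**Theorem 6.4.** *Let $\Theta$ be a non-negative test that does not depend on $G$, on a space of dimension at most $n^{2k}$. With probability at least $1-\varepsilon$, all $x$ satisfy $\mu(\Theta(x))\ge-\varepsilon\operatorname{wt}(\Theta)\|x\|^2$.*

*Proof.* Assume $\operatorname{wt}(\Theta)=1$, and let $x(G)$ minimize $\mu(\Theta(x))$ over the unit ball. The minimum is never positive. By Markov's inequality it suffices to show
$$\mathbb E_G\,\mu\big(\Theta(x(G))\big)\ge-\varepsilon^2=-n^{-T/1000}. \tag{6.1}$$

**Sampling.** Add independent random edges inside the blocks. They affect neither $\mu$ nor $x(G)$.

Let $m$ be the power of two in $[\kappa^{2.1},2\kappa^{2.1})$, and split every cell into $m$ equal parts. This gives $L\le2\kappa^{3.1}$ sets $U_a$ of size $N_0\ge\kappa^{18.9}/2$. Put $K=32\kappa^{9.3}\ge4L^3$. Then $KLH=O(\kappa^{18.6})$, so Theorem 6.3 applies to $X=x(G)x(G)^{\mathsf T}$. It gives a function $F$, which satisfies $\|F\|_{\rm F}\le1$ pointwise.

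For a matrix $A$, let $f_j(A;\xi)$ be the vector of values of $f_j$ on the rows of $A$, and similarly for $g_j$. Put
$$\Theta_\xi(A,A')=\sum_j\langle f_j(A;\xi),g_j(A';\xi)\rangle .$$
Then $\Theta_\xi(A,A)$ is non-negative and depends linearly on $A^{\mathsf T}A$. The weight bound gives
$$\sum_j\|f_j(A)\|\,\|g_j(A')\|\le\|A\|_{\rm F}\|A'\|_{\rm F}. \tag{6.2}$$

Let $\mathbb E'$ denote the average over boxes contained in the sample. A random box in a random sample is uniform, and on such boxes $M$ is determined by $z$. So the left side of (6.1) equals
$$\mathbb E_{\mathbf v,z}\,\mathbb E'\big[M\,\Theta(F,F)\big].$$
Let $F'=\sum_{|S|\le s}F_S$. We replace $F$ by $F'$, and then $M$ by $\omega_{\mathcal C}$. The resulting expression is non-negative, so it remains to bound the two errors.

**Two estimates.** Let $f$ be $P$-light with $|P|\le4d$, and let $P\subseteq P^*$ with $|P^*|\le T$. At most $n^{4d}\ell^T$ characters of $\xi_{P^*}$ occur in $f$. By Cauchy–Schwarz, every value $\sigma$ of $\xi_{P^*}$ satisfies
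$$\|f(\sigma,\cdot)\|\le n^{O(\eta T)}\|f\|. \tag{6.3}$$

Next, let $\psi(v)$ be the vector of values at $v$ of the characters of degree at most $4h$ on its cell. Let $\Sigma_c$ be the average of $\psi(v)\psi(v)^{\mathsf T}$ over the $m$ sampled vertices of cell $c$. Its diagonal entries are $1$, so $\|\Sigma_c\|_{\rm op}\ge1$. Its mean is the identity, and each entry has variance at most $1/m$. Hence
$$\prod_c\mathbb E\|\Sigma_c\|_{\rm op}^2\le(1+\ell/\sqrt m)^{2\kappa}\le2. \tag{6.4}$$

**Replacing $F$ by $F'$.** By (6.3), every $f$ as above satisfies $\mathbb E'f^2\le n^{O(\eta T)}\|f\|^2\prod_c\|\Sigma_c\|_{\rm op}$. Also $|M|\le\kappa^Tn^{O(\eta T)}$ pointwise. Write
$$\Theta(F,F)-\Theta(F',F')=\Theta(F-F',F)+\Theta(F',F-F').$$
Use (6.2) and $\mathbb E_z\|F'\|_{\rm F}^2\le\mathbb E_z\|F\|_{\rm F}^2\le1$. For a fixed sample, the error is at most
$$\kappa^Tn^{O(\eta T)}\Big(\prod_c\|\Sigma_c\|_{\rm op}\Big)\big(\mathbb E_z\|F-F'\|_{\rm F}^2\big)^{1/2}.$$
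Theorem 6.3 gives $\mathbb E_{\mathbf v,z}\|F-F'\|_{\rm F}^2\le5K^{-s}$. The matrices $\Sigma_c$ are independent, so by Cauchy–Schwarz and (6.4) the first error is at most
$$\kappa^TK^{-T/8}n^{O(\eta T)}\le\kappa^{-0.16T}n^{O(\eta T)}. \tag{6.5}$$

**Replacing $M$ by $\omega_{\mathcal C}$.** This error is the sum, over $|S|,|S'|\le s$, of
$$e_{S,S'}=\sum_{|C|>T}\mathbb E_{\mathbf v,z}\,\mathbb E'\big[\widehat\omega_C\,\Theta(F_S,F_{S'})\big].$$
Fix $S$ and $S'$, and identify $U=S\cup S'$ with the corresponding set of sampled vertices. Since $\Theta(F_S,F_{S'})$ depends only on the rows $z_U$, we may replace $\widehat\omega_C$ by $\mathbb E[\widehat\omega_C\mid z_U]$. This deletes every edge factor whose later endpoint is not in $U$.

Let $\mathcal C_U$ be the set of cells that do not meet $U$. For $U'\subseteq U$ and a sampled vertex $v$ in such a cell, let $w_{U'}(v)$ be the product of $G(u,v)/p$ over those $u\in U'$ that come after $v$ and lie in another block.

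Let $\Delta_c^{U'}$ be the average of $(w_{U'}(v)-1)\psi(v)\psi(v)^{\mathsf T}$ over the sampled vertices of $c$. Given the sample, the summands are independent with mean zero. Hence
$$\mathbb E\|\Delta^{U'}_c\|_{\rm op}^2\le\ell^2p^{-2s}/m\le n^{3\eta}\kappa^{-2.1}. \tag{6.6}$$

Consider the $j$th product in $\Theta$. Let $P^*=P_j\cup(\mathcal C\setminus\mathcal C_U)$, so that $|P^*|\le T/2+4d$, and fix $\xi_{P^*}$. Write $C=P\cup J$ with $P\subseteq P^*$ and $J\cap P^*=\emptyset$. Then $|J|\ge T/2-4d$, and (3.2) gives
$$\mathbb E[\widehat\omega_C\mid z_U]=\sum_{P'\subseteq P}(-1)^{|P\setminus P'|}\,\mathbb E[\omega_{P'}\mid z_U]\prod_{c\in J}\big(w_{U'}(\xi_c)-1\big),\qquad\text{where }U'=U\cap\xi_{P'} .$$
Here $\mathbb E[\omega_{P'}\mid z_U]\le n^{\eta T}$, and there are at most $4^T$ pairs $(P,P')$.

Now average over the cells outside $P^*$. In the basis of light characters, the product over $J$ becomes the bilinear form
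$$\bigotimes_{c\in J}\Delta_c^{U'}\otimes\bigotimes_{c\notin P^*\cup J}\Sigma_c .$$
Using (6.3), then (6.2), and $\|\Sigma_c\|_{\rm op}\ge1$, we get
$$|e_{S,S'}|\le n^{O(\eta T)}\,\mathbb E_{\mathbf v,z}\big[Y_U\,\|F_S\|_{\rm F}\|F_{S'}\|_{\rm F}\big],$$
where
$$Y_U=\sum_{U'\subseteq U}\ \sum_{\substack{J\subseteq\mathcal C_U\\|J|\ge T/2-4d}}\ \prod_{c\in J}\|\Delta_c^{U'}\|_{\rm op}\prod_{c\in\mathcal C_U\setminus J}\|\Sigma_c\|_{\rm op}.$$
Factors belonging to different cells are independent. The triangle inequality, (6.4) and (6.6) therefore give
$$(\mathbb EY_U^2)^{1/2}\le2^{2s+1}\sum_{i\ge T/2-4d}\big(n^{2\eta}\kappa^{-0.05}\big)^i\le\kappa^{-T/40}n^{O(\eta T)}.$$
With $\beta_S=(\mathbb E\|F_S\|_{\rm F}^4)^{1/4}$, Hölder's inequality yields $|e_{S,S'}|\le\kappa^{-T/40}n^{O(\eta T)}\beta_S\beta_{S'}$.

Since $\|F_S\|_{\rm F}\le2^{|S|}$ pointwise, we have $\beta_S^4\le4^{|S|}\,\mathbb E\|F_S\|_{\rm F}^2$. By Hölder's inequality again, and $K\ge4L^3$,
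$$\sum_S\beta_S\le\Big(\sum_SK^{|S|}\,\mathbb E\|F_S\|_{\rm F}^2\Big)^{1/4}\Big(\sum_S(4/K)^{|S|/3}\Big)^{3/4}\le5^{1/4}e^{3/4}.$$
So the second error is at most $\kappa^{-T/40}n^{O(\eta T)}=n^{-T/880+O(\eta T)}$. For small enough $\eta$, this and (6.5) add up to at most $n^{-T/1000}$, which proves (6.1). ∎

## 7 Concluding Remarks

Up to the constant in the exponent, we have determined the SoS size of the binary clique formula on random graphs, from polynomially sparse ones to those with polynomial clique number.

The main remaining problem is the unary encoding without a bound on the degree. A unary monomial can describe an arbitrary subset of each block, chosen after seeing the graph. Our argument needs all but a few blocks of a monomial to be described by a small function space that is fixed in advance. Even a unary SoS lower bound for bounded coefficients would be interesting.

We have not optimized the range of $k$. On $\mathcal G(n,1/2)$ one expects the size bound to hold up to $k=n^{1/2-\delta}$. Most of our loss comes from the condition $KLH\le N_0$ in Theorem 6.3.

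Finally, the proof of the second tameness property uses the full randomness of $G$. We do not know explicit tame graphs.
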